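\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,enumerate,mathtools}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Fprime}{\mathbb{F}_{\mathrm{prime}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\PG}{PG}
\newcommand{\del}{\!\setminus\!}
\newcommand{\con}{/}
\begin{document}
\sloppy

\title[Distance and Decoding Thresholds]{On the distance and decoding threshold of linear codes in minor-closed classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Let $\cC$ be a class of linear codes over a finite field that is closed under puncturing and shortening and omits some code over the prime subfield. We prove that every $[n,k,d]$ code in $\cC$ with $0<k<n$ satisfies $d\log\frac{n}{n-k}\le\kappa\log(k+1)$, where $\kappa$ depends only on $\cC$. So at a fixed rate the distance is $O(\log n)$, which is best possible. Nelson and van Zwam obtained $o(n)$ assuming an announced matroid structure theorem; we make no such assumption. We also prove the conjecture of Geelen, Gerards and Whittle that the maximum-likelihood decoding threshold of a proper minor-closed class of binary codes is either zero or equal to that of the cycle codes of graphs.
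\end{abstract}

\section{Introduction}

Fix a finite field $\bF$ of order $q$, with prime subfield $\Fprime$. An $[n,k,d]$ code is a linear code over $\bF$ of length $n$, dimension $k$ and minimum distance $d$; its \emph{rate} is $k/n$. A class of codes is \emph{minor-closed} if it is closed under puncturing, shortening and relabelling of coordinates. We call such a class \emph{proper} if it omits some code generated by a matrix over $\Fprime$. Over a prime field, this just says that some code is missing.

Nelson and van Zwam [\ref{nvz}] showed that a proper minor-closed class is not asymptotically good; that is, its codes of any fixed positive rate have distance $o(n)$. This was conjectured by Geelen, Gerards and Whittle [\ref{ggw}], and extends work of Kashyap [\ref{kashyap}]. The proof in [\ref{nvz}] is conditional on a structure theorem announced in [\ref{ggw}]. Grace and van Zwam [\ref{gvz}] later found a counterexample to the announced statement and proposed weaker conjectures in its place; we know of no published proof of these. Our first theorem is unconditional, and gives the correct order of growth.

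\begin{theorem}\label{main}
For every proper minor-closed class $\cC$ of linear codes over $\bF$ there is a constant $\kappa$ such that every $[n,k,d]$ code in $\cC$ with $0<k<n$ satisfies
\[ d\,\log\frac{n}{n-k}\le \kappa\log(k+1). \]
\end{theorem}

The \emph{cycle code} of a graph is the null space of its oriented incidence matrix. Graphs of large girth [\ref{es}] give cycle codes of any fixed rate with distance $\Omega(\log n)$, so the theorem is tight up to the constant. In fact only three orders of growth occur.

\begin{corollary}\label{three}
Let $\cC$ be a minor-closed class that is also closed under scaling coordinates, and let $0<R<1$. The largest distance of a code in $\cC$ of length at most $n$ and rate at least $R$ is
\begin{enumerate}[(i)]
\item $O(1)$, if $\cC$ omits some cycle code;
\item $\Theta(\log n)$, if $\cC$ is proper and contains all cycle codes;
\item $\Theta(n)$, if $\cC$ is not proper.
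\end{enumerate}
\end{corollary}

The next corollary is Conjecture 5.5 of [\ref{ggw}].

\begin{corollary}\label{girth}
For each $t$ there is a constant $c$ such that every cosimple $\bF$-representable matroid of rank $r\ge2$ with no $M(K_t)^*$-minor has girth at most $c\log r$.
\end{corollary}

We also obtain Conjectures 5.1 and 5.2 of [\ref{ggw}], with randomisation allowed. The algorithm is the random deletion that Chandrasekaran, Chekuri and Zhu [\ref{ccz}] analysed for regular matroids; they asked whether it works in every proper minor-closed binary class. For sharper counting bounds in regular matroids, see Streit [\ref{streit}].

\begin{corollary}\label{algorithm}
Let $\cC$ be a proper minor-closed class. For $\alpha\ge1$, an $[n,k,d]$ code in $\cC$ has $(k+1)^{O(\alpha)}$ words of weight at most $\alpha d$, and a word of weight $d$ can be found in randomised polynomial time.
\end{corollary}

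Theorem~\ref{main} says that no proper class beats the cycle codes by more than a constant factor. Our second theorem says that, on the binary symmetric channel, no proper class beats them at all. For a binary code $C$, let $\err_p(C)$ be the probability that maximum-likelihood decoding fails at bit-error rate $p$, with ties counted as failures. The \emph{threshold} $\theta_\cC(R)$ is the supremum of those $p\in[0,\frac12)$ for which $\cC$ has codes of rate at least $R$ with $\err_p$ arbitrarily small. Let $\cG$ be the class of binary cycle codes. The following is Conjecture 6.4 of [\ref{ggw}], restated as Conjecture 1.3 in [\ref{nvz2}].

\begin{theorem}\label{threshold}
Let $\cC$ be a proper minor-closed class of binary codes, and let $0<R<1$. If $\cG\subseteq\cC$, then $\theta_\cC(R)=\theta_\cG(R)$. Otherwise $\theta_\cC(R)=0$.
\end{theorem}

Hence the bound $\theta_\cG(R)\le(1-\sqrt R)^2/(2(1+R))$ of Nelson and van Zwam [\ref{nvz2}], which extends work of Decreusefond and Z\'emor [\ref{dz}], holds for every proper minor-closed binary class.

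Our starting point is an idea of Davies, Hatzel, Knauer, McCarty and Ueckerdt [\ref{dhkmu}], who combined matroid growth rates with Haussler's packing lemma. Lemma~\ref{weak} is their argument with a general exponent. It gives Corollary~\ref{three}(i) and the last sentence of Theorem~\ref{threshold}, for which we claim no novelty, and with Lemma~\ref{columns} it gives a power saving in the distance. To reach a logarithm, we show that the words of nearly minimum weight have bounded VC-dimension. For Theorem~\ref{threshold} we then prove an approximate structure theorem for binary codes of logarithmic distance (Theorem~\ref{structure}). We do not obtain the best value of $\kappa$, a deterministic algorithm, or thresholds over larger fields.

\section{Preliminaries}

We follow Oxley [\ref{oxley}] for matroids. Logarithms are natural, and a \emph{$\rho$-random} set contains each element independently with probability $\rho$.

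\subsection*{Codes and matroids}
Let $C$ be a subspace of $\bF^E$, and write $|z|$ for the weight of a word $z$. For $X\subseteq E$, the \emph{puncturing} $C|X$ consists of the restrictions to $X$ of all words, and the \emph{shortening} $C_X$ consists of the restrictions of the words supported in $X$. To shorten \emph{at} $T$ is to pass to $C_{E-T}$. The zero code has infinite distance. Since $(C_X)^\perp=C^\perp|X$, the duals of the codes in a proper minor-closed class form another such class. We identify binary words with their supports.

We write $N$ for the column matroid of a generator matrix of $C$, and $M=N^*$ for that of a parity-check matrix. The distance of $C$ is the girth of $M$. Shortening at $T$ replaces $M$ by $M\del T$ and $N$ by $N\con T$. Put $\nu(Z)=\dim C_Z$ and $\nu^*(Z)=\dim(C^\perp)_Z$. Then
\[ r_N(Z)=|Z|-\nu^*(Z)=\nu(E)-\nu(E-Z), \]
and the connectivity function of $M$ is
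\[ \lambda_M(Z)=r_M(Z)+r_M(E-Z)-r(M)=r_N(Z)-\nu(Z). \]

\subsection*{Set systems}
A family of sets \emph{shatters} $S$ if every subset of $S$ is its intersection with a member. By the Sauer--Shelah lemma, a family on $r$ points that shatters no $t$-element set has at most $(r+1)^t$ members. We also use Natarajan's extension of this, and Haussler's packing lemma in the form given in [\ref{mat}, Chapter 5].

\begin{lemma}[{[\ref{nat}]}]\label{natarajan}
If $r\ge1$ and $A\subseteq\bF^r$ has more than $(q^2r)^t$ members, then the projection of $A$ to some $t$ coordinates contains a product of $t$ two-element sets.
\end{lemma}

\begin{lemma}[{[\ref{haussler}]}]\label{packing}
For all $a,D\ge1$ there exists $a'$ with the following property. Suppose that a family of subsets of $V$ has at most $am^D$ distinct intersections with each $m$-element set, for all $m\ge1$, and that any two members differ in at least $s\ge1$ points. Then it has at most $a'(1+|V|/s)^D$ members.
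\end{lemma}

\subsection*{Clique minors}
The first result below is due to Geelen and Whittle. The second is a special case of the main tangle lemma of Geelen and Nelson; the number $\mu$ is the rank of $F$ in the tangle induced by $K$.

\begin{theorem}[{[\ref{gw}]}]\label{linear}
For each $t$ there exists $a$ such that every simple $\bF$-representable matroid of rank $r$ with no $M(K_t)$-minor has at most $ar$ elements.
\end{theorem}

\begin{lemma}[{[\ref{gn}, Section 8]}]\label{linking}
Let $v>h\ge1$, and let $m$ be sufficiently large. Let $M$ be a binary matroid with a minor $K\cong M(K_m)$, and let $F$ be a set of at most $h$ elements. Let $\mu$ be the minimum of $\lambda_M(Z)$ over the sets $Z\supseteq F$ for which $Z\cap E(K)$ does not span $K$. Then $M$ has a minor $M'$, whose ground set is the disjoint union of $F$ and a set $Q$, such that $M'|F=M|F$, $M'|Q\cong M(K_{v+1})$ and $\lambda_{M'}(F)=\mu$.
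\end{lemma}

A binary matroid is \emph{outerplanar} if it has no $M(K_4)$- or $M(K_{2,3})$-minor. Such a matroid is the cycle matroid of a series-parallel graph with no $K_{2,3}$-minor, and hence of an outerplanar graph.

\section{Small Circuits}

In this section we prove Theorem~\ref{main}. Unless stated otherwise, $\cC$ is a proper minor-closed class, and constants depend only on $\cC$. The first lemma is a form of a theorem of Geelen and Kabell [\ref{gk}]; we include a proof because our classes need not be closed under scaling.

\begin{lemma}\label{columns}
There exists $D$ such that a rank-$r$ generator matrix or parity-check matrix of a code in $\cC$ has at most $(r+1)^D$ distinct columns.
\end{lemma}
\begin{proof}
By duality it suffices to consider generator matrices. Let $A$ be an $h\times h'$ matrix over $\Fprime$ that generates a code outside $\cC$, and let $t=h+hh'q$. Suppose that $D$ is large and that the bound fails for some matrix. We may assume that the unit vectors of $\bF^r$ are among its columns. By Lemma~\ref{natarajan} and the pigeonhole principle, there are distinct $a,b\in\bF$ and a set $I$ of $t+1$ rows on which the columns take every value in $\{a,b\}^I$.

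Shortening at a coordinate takes the quotient by its column. Shorten at the unit columns outside $I$ and then, if $a\ne0$, at a column equal to $(a,\dotsc,a)$. After puncturing and row operations, the columns are the nonzero $0/1$ vectors of $\bF^t$.

Name the unit vectors of this space $x_i$ and $y_{ijl}$, for $i\le h$, $j\le h'$ and $l\le q$. Shorten at every $x_i+y_{ijl}$, so that $y_{ijl}$ becomes $-x_i$. Choose $c_{ij}\in\{1,\dotsc,q\}$ equal to $-A_{ij}$ in $\bF$. Then $\sum_i\sum_{l\le c_{ij}}y_{ijl}$ becomes the $j$th column of $A$. So $A$ generates a code in $\cC$, a contradiction.
\end{proof}

\begin{lemma}\label{weak}
Let $\cC$ be a minor-closed class whose rank-$r$ parity-check matrices have at most $a(r+1)^D$ distinct columns, where $D\ge1$. Then every nonzero $[n,k,d]$ code in $\cC$ has $k=O((n/d)^D)$.
\end{lemma}
\begin{proof}
We may assume that $d>4$. Take a parity-check matrix $[I\,|\,A]$. Any two of the $k$ columns of $A$ differ in at least $d-2$ rows. Encode a column $x$ as the set of pairs $(i,x_i)$, in a ground set of size at most $qn$. Any $m$ points involve at most $m$ rows, and these rows give a parity-check matrix of a puncturing of the code. So there are at most $a(m+1)^D$ intersections with the $m$ points, and Lemma~\ref{packing} applies.
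\end{proof}

Theorem~\ref{linear} allows us to take $D=1$ in the following case.

\begin{corollary}\label{clique}
For each $t$, the nonzero $[n,k,d]$ codes whose parity-check matroids have no $M(K_t)$-minor satisfy $kd=O(n)$.
\end{corollary}

The next lemma is the key step. It applies Lemma~\ref{weak} to the union of a few short words, where the ratio of length to distance is bounded.

\begin{lemma}\label{supports}
There exists $b$ such that, if $C\in\cC$ has dimension at most $k$ and distance at least $d$, then the nonzero words of weight at most $2d$ have at most $(k+1)^b$ distinct supports.
\end{lemma}
\begin{proof}
Suppose that these supports shatter a set of $2^h$ coordinates, and index those coordinates by the subsets of $\{1,\dotsc,h\}$. For each $i\le h$, choose a word of weight at most $2d$ that is nonzero on exactly those of the coordinates whose index contains $i$. Let $X$ be the union of the $h$ supports.

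Since $|X|\le2hd$, Lemmas~\ref{columns} and~\ref{weak} give $\dim C_X=O(h^D)$. But the $2^h-1$ coordinates with nonempty index have distinct columns in a generator matrix of $C_X$. By Lemma~\ref{columns} we have $2^h-1=O(h^{D^2})$, so $h$ is bounded.

Coordinates with equal columns in a generator matrix of $C$ lie in the same supports. We may therefore apply the Sauer--Shelah lemma on at most $(k+1)^D$ representative coordinates, and the result follows.
\end{proof}

We now destroy the short words one scale at a time. Fenner, Gurjar and Thierauf [\ref{fgt}] used a similar doubling of the girth to isolate perfect matchings.

\begin{lemma}\label{erasure}
There exists $\kappa_0$ such that the following holds for $k\ge1$ and real $d>0$. If $C\in\cC$ has dimension at most $k$ and distance at least $d$, and $X$ is a $(k+1)^{-\kappa_0/d}$-random set of coordinates, then $\bP(C_X\ne0)\le\frac1{2(k+1)}$.
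\end{lemma}
\begin{proof}
Let $a=b+3$ and $\kappa_0=4a$. For $i\ge0$, let $Y_i$ be a $(k+1)^{-a(i+1)/(2^id)}$-random set, chosen independently. Since $\sum_{i\ge0}(i+1)2^{-i}=4$, we may take $X=\bigcap_iY_i$.

Let $C_i$ be the shortening of $C$ to $Y_0\cap\dots\cap Y_{i-1}$, with $C_0=C$. Suppose that $C_i$ has distance at least $2^id$. It has at most $(k+1)^b$ nonempty supports of size at most $2^{i+1}d$, and each lies in $Y_i$ with probability at most $(k+1)^{-a(i+1)}$. If none does, then $C_{i+1}$ has distance at least $2^{i+1}d$. So $C_X=0$, except with probability at most
\[ \sum_{i\ge0}(k+1)^{b-a(i+1)}\le2(k+1)^{-3}\le\tfrac1{2(k+1)}. \qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\rho=(k+1)^{-\kappa_0/d}$, let $X$ be $\rho$-random, and let $x=1-k/n$. Note that $x\ge1/(k+1)$. Since $\dim C_X\ge k-|E-X|$, Lemma~\ref{erasure} gives
\[ k-(1-\rho)n\le\bE\dim C_X\le kx/2. \]
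Hence $\rho\le x+x(1-x)/2\le\sqrt x$. This is the theorem with $\kappa=2\kappa_0$.
\end{proof}

As $\log\frac n{n-k}\ge k/n$, every nonzero $[n,k,d]$ code in $\cC$ satisfies
\begin{equation}\label{kd}
kd\le\kappa n\log(k+1);
\end{equation}
the case $k=n$ is trivial.

\begin{corollary}\label{generate}
If $C\in\cC$ has length $n$, then its words of weight at most $\ell$ span a subcode of codimension at most $\kappa n\log(n+1)/\ell$.
\end{corollary}
\begin{proof}
Shorten $C$ at an information set of this subcode. The dimension of the result is the codimension in question, and its distance exceeds $\ell$. Now apply (\ref{kd}).
\end{proof}

\section{Consequences}

In this section we prove the three corollaries from the introduction.

\begin{proof}[Proof of Corollary~\ref{three}]
Every graph is a minor of a clique, and graphic matroids are uniquely representable up to row operations and scaling. So in case (i) the parity-check matroids exclude some $M(K_t)$, and Corollary~\ref{clique} applies. Case (ii) follows from Theorem~\ref{main} and [\ref{es}]. Case (iii) is the Gilbert--Varshamov bound over $\Fprime$.
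\end{proof}

\begin{proof}[Proof of Corollary~\ref{girth}]
The codes whose generator matroids have no $M(K_t)$-minor form a proper minor-closed class. If the given matroid is the parity-check matroid of an $[n,k,d]$ code, then the generator matroid is simple, so $n=O(k)$ by Theorem~\ref{linear}. Thus $d=O(\log(k+1))$ by (\ref{kd}). If $d\ge3$, then the parity-check columns are distinct, so $k\le n\le(r+1)^D$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{algorithm}]
Let $\rho=(k+1)^{-\kappa_0/d}$ and $\sigma=(q^\rho-1)/(q-1)$. We use an inequality of the kind proved by Samorodnitsky [\ref{sam}]. If adding an element to a set always increases a function $f$ by between $0$ and $1$, then $\bE_\sigma q^{f}\le q^{\bE_\rho f}$, where the subscripts indicate $\sigma$-random and $\rho$-random sets. This follows by induction on the number of elements, since $1-\sigma+\sigma x\le x^\rho$ for $1\le x\le q$ by concavity. Taking $f(X)=\dim C_X$ and using Lemma~\ref{erasure}, we get $\sum_{z\in C}\sigma^{|z|}\le q^{1/2}$. The derivative of $\log\sigma$ with respect to $\log\rho$ is at most $1+\log q$, so $\sigma\ge\rho^{1+\log q}$. The counting bound follows.

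For the algorithm, let $z$ have weight $d$ and support $S$. For each word $y\notin\langle z\rangle$, some $y-az$ has at least $d/q$ zeros in $S$. So $y$ has weight at least $d/q$ outside $S$. Let $X$ be $(k+1)^{-q\kappa_0/d}$-random. Then $S\subseteq X$ with probability $(k+1)^{-q\kappa_0}$. Given this, Lemma~\ref{erasure} applied to $C|(E-S)$ shows that $C_X$ is spanned by $z$ with probability at least $\frac12$. We repeat this trial polynomially often for each possible value of $d$, and return the lightest nonzero word found.
\end{proof}

\section{Towers}

From now on all codes and matroids are binary, and $\cC$ is a proper minor-closed class. In this section we show that, under a connectivity hypothesis, the generator matroid of a code in $\cC$ is close to being locally outerplanar.

A \emph{tower of height $j$} in a matroid $N$ is a disjoint union $F=F_1\cup\dots\cup F_j$ such that each $(N\con(F_1\cup\dots\cup F_{i-1}))|F_i$ is isomorphic to $M(K_4)$ or $M(K_{2,3})$. We call $N$ \emph{$s$-locally outerplanar} if each restriction with at most $s$ elements is outerplanar.

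\begin{lemma}\label{greedy}
For all $N$, $j$ and $s$, there is a set $T$ of at most $js$ elements such that $N\con T$ either is $s$-locally outerplanar or has a tower of height $j$.
\end{lemma}
\begin{proof}
Suppose that the first outcome never holds. For $i=1,\dotsc,j$ in turn, choose a minimal non-outerplanar restriction of $N\con(X_1\cup\dots\cup X_{i-1})$ with at most $s$ elements, and call its ground set $X_i$. By minimality, contracting some independent subset $T_i$ of it leaves a copy of $M(K_4)$ or $M(K_{2,3})$ on $F_i=X_i-T_i$. The set $T_{i+1}\cup\dots\cup T_j$ is independent in $N\con(X_1\cup\dots\cup X_i)$, so contracting it does not affect this copy. Take $T=\bigcup_iT_i$.
\end{proof}

\begin{lemma}\label{tower}
There exist $j$ and $m$ such that no code in $\cC$ has all of the following properties:
\begin{enumerate}[(i)]
\item $M$ has girth greater than $6j$ and has an $M(K_m)$-minor;
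\item whenever $\lambda_M(Z)<6j$, one of $Z$ and $E-Z$ is independent in $M$;
\item $N$ has a tower of height $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{columns} there exists $t$ such that no parity-check matroid of a code in $\cC$ has a $\PG(t-1,2)$-minor. Let $j$ be large in terms of $t$, and $m$ large in terms of $j$. Suppose that $C\in\cC$ has the three properties, with clique minor $K$ and tower $F=F_1\cup\dots\cup F_j$. As $F$ is independent in $M$, we have $\lambda_M(F)=r_N(F)\le6j$.

Suppose that some $Z\supseteq F$ has $\lambda_M(Z)<\lambda_M(F)$, and that $Z\cap E(K)$ does not span $K$. Then $Z$ is dependent in $M$, as otherwise $\lambda_M(Z)=r_N(Z)\ge r_N(F)$. So $E-Z$ is independent, and $r_N(E-Z)=\lambda_M(Z)<6j$. Moreover $E(K)-Z$ spans $K$, so $Z\cap E(K)$ has rank less than $6j$ in $K$ and has at most $(6j)^2$ elements. Together these facts bound the rank of the minor $K^*$ of $N$, which is impossible for large $m$.

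Lemma~\ref{linking} therefore gives a minor $M'$ on $F\cup Q$, in which $F$ is independent, $\lambda_{M'}(F)=r_N(F)$, and $Q$ is a large clique. Represent $M'$ so that $Q$ consists of the vectors of weight one or two in a subspace $\bF_2^V$. If $C'$ is the code with parity-check matroid $M'$, then $C'|F$ is a subspace of $C|F$ of dimension $\lambda_{M'}(F)$, so the two are equal. Summing the vectors of the elements of a word thus defines an injective linear map $\phi\colon C|F\to\bF_2^V$.

Let $H_i$ be the copy of $M(K_4)$ or $M(K_{2,3})$ on $F_i$. We choose bases $B_i$ of $H_i$ in the order $i=j,\dotsc,1$. At step $i$, let $W_i$ be the space of words of $C|F$ that vanish on
\[ F_1\cup\dots\cup F_{i-1}\cup B_{i+1}\cup\dots\cup B_j. \]
Restriction to $F_i$ maps $W_i$ isomorphically onto the cocycle space of $H_i$. It follows that the spaces $W_i$ are linearly independent.

Let $c_i\in W_i$ restrict to a cocircuit of $H_i$, and choose $B_i$ to meet this cocircuit in a single element $e_i$. In the end $B=\bigcup_iB_i$ is a basis of $N|F$, and $c_i\cap B=\{e_i\}$. No nonzero word of $C|F$ avoids $B$, so $F-B$ is skew to $Q$ in $M'$. Hence in $M'\con(F-B)$ the clique is unchanged, and $e_i$ is represented by $\phi(c_i)$.

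Now $M(K_4)$ has rank $3$ and has $7$ cocircuits, while $M(K_{2,3})$ has rank $4$ and has $11$. So at step $i$ we may add to the clique one of more than $\binom{r+1}2$ nonzero vectors in $\phi(W_i)$, where $r=\dim W_i\le4$. Fix a $t$-element set $S_0\subseteq V$.

\begin{claim}
We can add vectors $w_1,\dotsc,w_{2^t}$, and choose disjoint pairs $A_{a,1},A_{a,2},A_{a,3}\subseteq V-S_0$ for $a\le2^t$, so that $w_a$ has odd weight on each $A_{a,l}$ and even weight on each $A_{a',l}$ with $a'>a$.
\end{claim}
\begin{proof}
Suppose that $w_1,\dotsc,w_{a-1}$ and their pairs are chosen, and let $S$ be the union of $S_0$ and these pairs. Partition $V-S$ into classes according to the values of $w_1,\dotsc,w_{a-1}$. Call a class \emph{big} if it has at least $64$ members, and let $U$ be the space of vectors that are constant on each big class. Then $\dim U\le|S|+64\cdot2^{a-1}$. Skip each step at which $\phi(W_i)\cap U\ne0$, choosing $B_i$ arbitrarily. By independence, at most $\dim U$ consecutive steps are skipped, and $j$ is large enough to allow this.

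So let $W=\phi(W_i)$ meet $U$ trivially. In each big class, choose four \emph{reference} coordinates that agree on all of $W$. Consider the functionals $x\mapsto x_u+x_{u'}$, where $u$ is a non-reference coordinate in a big class and $u'$ is a reference coordinate in the same class. They have no common nonzero root in $W$, so $r$ of them form a basis of the dual of $W$. We can choose their pairs $\{u,u'\}$ to be disjoint. Only $\binom{r+1}2$ nonzero vectors in $\bF_2^r$ have weight at most two, so some available vector has odd weight on three of the pairs. Take it as $w_a$. The earlier vectors are constant on each of these pairs.
\end{proof}

We define a linear map $\psi\colon\bF_2^V\to\bF_2^t$ by its values on the coordinates. Send $S_0$ to a basis, send both members of $A_{a,l}$ to a value $y_{a,l}$, and send everything else to zero. By the claim,
\[ \psi(w_a)=y_{a,1}+y_{a,2}+y_{a,3}+u_a, \]
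where $u_a$ is determined by the values $y_{a',l}$ with $a'<a$. We choose the values in order of $a$. Let $Y$ consist of zero and the values used so far. If $Y\ne\bF_2^t$, then $Y$ is not closed under addition, so $|Y+Y|>|Y|$. We can thus choose $y_{a,1},y_{a,2}\in Y$ such that $y_{a,3}=y_{a,1}+y_{a,2}+u_a$ is not in $Y$; this makes $\psi(w_a)=0$. Within $2^t$ steps we have $Y=\bF_2^t$, and we give any remaining pairs the value zero.

Contract all the elements of $Q$, and all the $w_a$, that lie in the kernel of $\psi$. By induction on $a$, every unit vector is then in the span of $S_0$, so the contracted elements span the kernel. The unit vectors take every nonzero value under $\psi$. So $M$ has a $\PG(t-1,2)$-minor, a contradiction.
\end{proof}

The short circuits of a locally outerplanar matroid behave like the vertices of a graph. The \emph{star} of a vertex is the set of non-loop edges incident with it, and $\partial A$ denotes the edge cut of a vertex set $A$.

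\begin{lemma}\label{graph}
Let $g,\ell\ge3$, and let $N$ be $g\ell$-locally outerplanar, with parallel classes of size at most $P$, where $P\ge1$. There is a graph $G$ with edge set $E(N)$ and a vertex $o$ such that
\begin{enumerate}[(i)]
\item the star of each vertex other than $o$ is a circuit of $N$ of size at most $\ell$;
\item each circuit of $N$ of size at most $\ell$ is $\partial A$ for a set $A\not\ni o$ of at most $2\ell P$ vertices;
\item $G-o$ has girth greater than $g$.
\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{face} is a circuit of the simplification of $N$ that has size at most $\ell$ and spans no further point. The union of at most $g$ faces is represented by a simple outerplane graph. In this graph each of them is an induced cycle, and so bounds an inner face. Hence each point lies in at most two faces. Since the inner dual of an outerplane graph is a forest, no cyclic sequence of at most $g$ faces has consecutive members sharing distinct points.

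Take the faces and $o$ as vertices. Turn each parallel class into a path whose edges are its elements, joining the two faces that contain it, with $o$ in place of any missing face. Turn each loop of $N$ into a pendant edge at $o$. Then (i) and (iii) hold.

By splitting along chords, a circuit of size $s$ in the simplification, where $s\le\ell$, is a sum of at most $s-2$ faces involving at most $2s-3$ points. Every even subset of a parallel class is a sum of stars of inner vertices of its path. This gives (ii).
\end{proof}

\section{The Structure Theorem}

In this section we show that a code in $\cC$ of positive rate and logarithmic distance has a shortening that is nearly a cycle code. The choice of a minimal shortening is modelled on Mader's argument for highly connected subgraphs [\ref{mader}], and the use of balls on Thomassen's argument for graphs of large girth [\ref{thomassen}].

\begin{theorem}\label{structure}
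Let $R,c,\delta>0$, and let $n_0$ be sufficiently large. If $C\in\cC$ has length $n_0$, rate at least $R$ and distance at least $c\log n_0$, then $C$ has a shortening, of some length $n'\ge\log n_0$ and of rate at least $R-\delta$, that is a subcode of codimension at most $\delta n'$ in a cycle code.
\end{theorem}
\begin{proof}
Let $L=c\log n_0$. Asymptotic notation refers to $n_0\to\infty$. Take $j$ and $m$ from Lemma~\ref{tower}, and let $\kappa$ serve for both $\cC$ and its dual class. By (\ref{kd}), every set $Z$ satisfies
\begin{equation}\label{sparse}
\nu(Z)\le\kappa|Z|\log(|Z|+1)/L.
\end{equation}
In particular, $\nu(Z)\le R|Z|/2$ whenever $|Z|\le3L^4$.

Choose a minimal set $X$ with $|X|\ge L^4$ and $\nu(X)\ge R|X|-L^2$. Then $|X|>3L^4$. Replace $C$ by $C_X$, and write $E$ for $X$ and $n$ for $|X|$. If $0<|Z|\le n/2$, then minimality applied to $E-Z$ gives $r_N(Z)>R|Z|$. If also $|Z|\ge L^4$, it gives $\nu(Z)<R|Z|-L^2$. So for $|Z|\le n/2$ we have
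\begin{equation}\label{expand}
r_N(Z)\ge R|Z|\quad\text{and}\quad\lambda_M(Z)\ge\min(L^2,R|Z|/2).
\end{equation}

\begin{claim}\label{cutoff}
If $|T|=O(L)$ and $N\con T$ has a tower of height $j$, then there is a set $Z\subseteq E-T$, dependent in $M$, with $\lambda_{M\del T}(Z)<6j$ and $|Z|\le2(6j+|T|)/R$.
\end{claim}
\begin{proof}
The shortening of $C$ at $T$ has rate at least $R/2$ and distance at least $L$, so $M\del T$ has an $M(K_m)$-minor by Corollary~\ref{clique}. Thus condition (ii) of Lemma~\ref{tower} fails for $M\del T$. Let $Z$ be the smaller side of a partition for which it fails. Then $\lambda_M(Z)<6j+|T|$, and (\ref{expand}) bounds $|Z|$.
\end{proof}

Let $\ell=\lceil L^{1/3}\rceil$, and apply Lemma~\ref{greedy} with $s=\ell^2$ to get a set $T_0$ of size at most $j\ell^2$. If $N\con T_0$ had a tower of height $j$, then \ref{cutoff} would give a dependent set of size less than $L$. So $N'=N\con T_0$ is $\ell^2$-locally outerplanar. Let $C'$ be the shortening of $C$ at $T_0$, and let $E'=E-T_0$. From now on $\nu^*$ refers to $C'$. By (\ref{expand}),
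\begin{equation}\label{rank}
r_{N'}(Z)\ge R|Z|-j\ell^2\quad\text{for $Z\subseteq E'$ with $|Z|\le n/2$.}
\end{equation}
In particular, the parallel classes of $N'$ have size $O(\ell^2)$.

Let $G$ and $o$ be given by Lemma~\ref{graph} for $N'$, with $g=\ell$. Every cut of $G$ lies in $(C')^\perp$, so $C'$ is a subcode of the cycle code of $G$. It has rate $R-o(1)$ or more, so it remains to bound the codimension.

Let $t=\lceil\log^2L\rceil$. Choose a maximal set of \emph{roots} in $G$, including $o$, at pairwise distance greater than $2t+2$. Let $Y$ be the edge set of a breadth-first spanning forest grown from the roots, and call the vertex sets of its trees \emph{cells}. Each tree has depth at most $2t+2$, and each cell contains the ball of radius $t+1$ about its root. If $z\in C'$, then $z\cap Y$ is the sum of the paths in $Y$ from the ends of the edges of $z-Y$ to their roots. Hence
\begin{equation}\label{stretch}
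|z-Y|\ge L/(4t+5)\quad\text{for all nonzero $z\in C'$.}
\end{equation}

\begin{claim}\label{dual}
If $S\subseteq E'-Y$ and $|S|=O(L)$, then $\nu^*(S)=O(L^{2/3}\log L)$.
\end{claim}
\begin{proof}
Call a cell \emph{small} if it avoids $o$ and has at most $L^2$ vertices. In a small cell, the ball of radius $t+1$ about the root induces a tree, by Lemma~\ref{graph}(iii). Since $(1+R/2)^t>L^2$, some concentric ball $A$ of radius at most $t$ has $|\partial A|\le R|A|/2$. Let $Z_A$ be the set of edges incident with $A$. It is nonempty, lies within the cell, and is spanned in $N'$ by $\partial A$. So $r_{N'}(Z_A)\le R|Z_A|/2$. Applying (\ref{rank}) to a union of at most $L$ of the disjoint sets $Z_A$, we see that there are at most $2j\ell^2/R$ small cells.

A circuit of $N'$ of size at most $\ell$ is $\partial A$ for a set $A\not\ni o$ of $O(\ell^3)$ vertices. If the circuit avoids $Y$, then $A$ is a union of small cells. So these circuits span a space of dimension $O(\ell^2)$. Corollary~\ref{generate}, applied to the shortening of $(C')^\perp$ to $S$, now gives $\nu^*(S)=O(\ell^2+L\log L/\ell)$.
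\end{proof}

The cut space of $G$ has dimension at least $|Y|$, and $\dim(C')^\perp\le|Y|+\nu^*(E'-Y)$. It therefore suffices to show that $\nu^*(E'-Y)\le\delta n/2$. Suppose not. As $\log n\le L/c$, there is an integer $\ell'=O(L)$ with $\ell'\ge3$ and $\kappa\log(n+1)/\ell'\le\delta/8$. Apply Lemma~\ref{greedy} to $N'\del Y$ with $s=3\ell'$, obtaining $T\subseteq E'-Y$ with $|T|=O(L)$.

Suppose first that $N'\del Y\con T$ is $3\ell'$-locally outerplanar. Its cycle space has dimension at least $\delta n/2-|T|$, so by Corollary~\ref{generate} its circuits of size at most $\ell'$ span a space of dimension at least $\delta n/4$. By Lemma~\ref{graph}, this space has a basis of stars, whose sizes sum to at most $2n$. At least $\delta n/8$ of them have size at most $16/\delta$. The union of $T$ with $\lceil L\rceil$ of these is a set $S$ with $|S|=O(L)$ and $\nu^*(S)\ge L$, contrary to \ref{dual}.

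So $N'\con T$ has a tower of height $j$. Apply \ref{cutoff} to $T_0\cup T$. The resulting set $Z$ has size $O(L)$ and contains a nonzero word $z\in C'$. By (\ref{sparse}),
\[ r_{N'\con T}(Z)<6j+\nu(Z)=O(\log L). \]
On the other hand, (\ref{stretch}) and \ref{dual} give
\[ r_{N'\con T}(Z)\ge|z-Y|-\nu^*\big((z-Y)\cup T\big)\ge\frac L{4t+5}-O(L^{2/3}\log L). \]
For large $L$ this is a contradiction.
\end{proof}

\section{Cycle Codes}

In this section we show that a subcode of small codimension in a cycle code cannot have a better threshold than cycle codes do. Given an error set $e$, put $w(z)=|z-e|-|z\cap e|$, so that $|e+z|=|e|+w(z)$. Then $\err_p(C)$ is the probability, for $p$-random $e$, that some nonzero $z\in C$ has $w(z)\le0$. It is nondecreasing in $p$, and shortening does not increase it. The second moment calculation below follows the method of Lyons [\ref{lyons}], as used in [\ref{dz}] and [\ref{nvz2}].

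\begin{lemma}\label{transfer}
Let $0<p'<p<\frac12$ and $0<\eps<R$. There exists $\delta>0$ with the following property. Suppose that a cycle code of length $n\ge1/\delta$ has a subcode $C$ of rate at least $R$ and codimension at most $\delta n$, with $\err_p(C)\le\delta$. Then there are cycle codes of rate at least $R-\eps$ with $\err_{p'}$ arbitrarily small.
\end{lemma}
\begin{proof}
Let $\beta=2\sqrt{p'(1-p')}$, and choose $\tau$ with $\beta<\tau<2\sqrt{p(1-p)}$. For odd $b$, let $\pi$ be the probability that a $p$-random set contains a majority of $b$ given elements. Since $\pi^{1/b}\to2\sqrt{p(1-p)}$, we can fix an odd $b\ge3$ with $\pi>\tau^b$. Let $\Delta=\lceil8/\eps\rceil+2$. Let $T=Jb$ be a large multiple of $b$, and let $\delta$ be small in terms of $T$. Let $G$ be the underlying graph, without isolated vertices, and let $e$ be $p$-random.

\begin{claim}\label{gain}
Let $\gamma>0$, and let $\sigma$ and $\delta$ be sufficiently small in terms of $\gamma$ and $p$. With probability at least $1-2\delta$, no edge set $z$ with at most $\sigma n$ vertices of odd degree has $w(z)\le-\gamma n$.
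\end{claim}
\begin{proof}
The sets $z$ in question lie in at most $2^{\delta n}\sum_{i\le\sigma n}\binom{2n}i$ cosets of $C$. Fix one coset, and consider the correctly decoded error sets $e$ for which it contains a set $z_e$ with $w(z_e)\le-\gamma n$. Correctly decoded error sets lie in distinct cosets, so $e\mapsto e+z_e$ is injective. It multiplies probabilities by at least $((1-p)/p)^{\gamma n}$. So these error sets have total probability at most $(p/(1-p))^{\gamma n}$. Sum over the cosets and add $\err_p(C)$.
\end{proof}

Split the vertices of degree greater than $\Delta$ to make the maximum degree at most $\Delta$. This adds at most $2n/\Delta\le\eps n/4$ vertices, and \ref{gain} remains true for the new graph. Next take a maximal family of edge-disjoint cycles of length at most $2T$. They have fewer than $\eps n/4$ edges in total. Otherwise, with probability at least $\frac12$, at least $\eps p^{2T}n/(16T)$ of them would lie in $e$, contrary to \ref{gain} with $\sigma=0$. Delete these edges. The girth now exceeds $2T$, so the paths of length at most $T$ from any vertex form a tree.

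Call a vertex $v$ \emph{thin} if there is a set $\Pi_v$ of nontrivial paths from $v$, containing an initial segment of every length-$T$ path from $v$, with $\sum_{P\in\Pi_v}\tau^{|P|}\le1$. Otherwise call $v$ \emph{thick}. A path of length $T$ is \emph{good} if each initial segment $P$ has $w(P)\le-|P|/b$.

\begin{claim}\label{good}
There exists $c_0>0$, independent of $T$ and $\delta$, such that each thick vertex starts two edge-disjoint good paths with probability at least $c_0^2$.
\end{claim}
\begin{proof}
By the max-flow min-cut theorem, there is a probability measure on the length-$T$ paths from a thick vertex in which each initial segment $P$ has measure at most $\tau^{|P|}$. No first edge has measure more than $\tau$, so two first edges have measure at least $1/K$, where $K=\Delta/(1-\tau)$. The two corresponding subtrees are edge-disjoint. Let $\mu$ be the measure conditioned on one of these edges; it gives each initial segment $P$ measure at most $K\tau^{|P|}$.

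Cut each path into $J$ blocks of length $b$. Call it \emph{marked} if $e$ contains its first two blocks and a majority of every later block. A marked path is good, and a path is marked with probability $\pi_0=p^{2b}\pi^{J-2}$. Two paths that share exactly $i$ complete blocks are both marked with probability at most $\pi_0\pi^{J-i-1}$. So the $\mu$-measure $W$ of the marked paths has $\bE W=\pi_0$ and
\[ \bE W^2\le\sum_{i\ge0}K\tau^{bi}\pi_0\pi^{J-i-1}=\pi_0^2\cdot\frac{K\pi p^{-2b}}{1-\tau^b/\pi}. \]
By the Cauchy--Schwarz inequality, $\bP(W>0)$ is at least a constant $c_0$. The events for the two subtrees are independent.
\end{proof}

\begin{claim}
There are fewer than $\eps n/(4\Delta)$ thick vertices.
\end{claim}
\begin{proof}
Suppose not, and put $c_1=c_0^2\eps/(12\Delta)$. There are at most $2n$ vertices, so by \ref{good}, with probability at least $c_1$, at least $c_1n$ vertices start two edge-disjoint good paths. Suppose that this happens.

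We grow a subgraph $H$, initially empty. While some such vertex lies outside $H$, add its two good paths, stopping each at its first vertex in $H$. If a path never meets $H$, call its last vertex a \emph{free end}. At the end we have $|E(H)|\ge c_1n/2$ and $w(E(H))\le-|E(H)|/b$, and there are at most $n/T$ free ends.

If all free ends are identified, then each step adds an ear, so the resulting graph has no bridge. A uniformly random member of its cycle space then contains each edge with probability $\frac12$. Hence some $z\subseteq E(H)$ has $w(z)\le-c_1n/(4b)$, and has odd degree only at free ends. For large $T$ and small $\delta$, this contradicts \ref{gain} with $\sigma=1/T$.
\end{proof}

Delete the thick vertices and then the acyclic components, obtaining a graph $G'$. Its cycle space has dimension at least $(R-3\eps/4)n$, and it has at most $n/(2T)$ components. So $|E(G')|-|V(G')|\ge(R-7\eps/8)n$.

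Let $a_s$ be the number of non-backtracking walks of length $s$ in $G'$. Each is a concatenation of at most $s$ members of the sets $\Pi_v$, followed by a walk of length less than $T$. Therefore $a_s\tau^s\le2n(s+1)\Delta^T$, and $a_s\beta^s$ decays exponentially.

Take a random $h$-fold cover of $G'$, in which each edge lifts to an independent uniformly random perfect matching. The cover has at most $ha_s$ cycles of length $s$. For $s\le\sqrt h/2$, their expected number is at most $a_sh^s(h-s)^{-s}\le2a_s$. Given $\xi>0$, choose $s_0$ large and then $h$ much larger. By Markov's inequality, some cover has at most $6\sum_{s<s_0}a_s$ cycles of length less than $s_0$, while the sum of $\beta^{|Z|}$ over its other cycles $Z$ is at most $\xi$. Delete an edge from each of the short cycles. For large $h$, the resulting cycle code has rate at least $R-\eps$.

If decoding fails, then some cycle $Z$ has $w(Z)\le0$. At error rate $p'$ this has probability at most $\beta^{|Z|}$ for each $Z$, so $\err_{p'}\le\xi$.
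\end{proof}

\section{The Threshold}

We can now combine Theorem~\ref{structure} with Lemma~\ref{transfer}.

\begin{proof}[Proof of Theorem~\ref{threshold}]
A nonzero code of distance $d$ has $\err_p\ge p^d$. So if $\cG\not\subseteq\cC$, then $\theta_\cC(R)=0$ by Corollary~\ref{three}(i). If $\cG\subseteq\cC$, then $\theta_\cC(R)\ge\theta_\cG(R)$. For the reverse inequality, let $0<p'<p<p_1<\theta_\cC(R)$; we show that $p'\le\theta_\cG(R)$. There is a sequence of codes $C\in\cC$ of rate at least $R$ with $\err_{p_1}(C)\to0$. Their distances, and so their lengths $n$, tend to infinity.

We first raise the rate. Define $\eta$ by $p_1=(1-\eta)p+\eta/2$. A $p_1$-random error set can be generated by choosing an $\eta$-random set $S$, and then using error rate $\frac12$ on $S$ and $p$ elsewhere. For any word $z$, we have $w(z\cap S)\le0$ with probability at least $\frac12$. So the probability that some nonzero $z\in C$ has $w(z-S)\le0$ is at most $2\err_{p_1}(C)$. We can therefore fix $S$, with $|S|\ge\eta n/2$, so that the conditional probability of this event tends to zero. In particular $S$ contains no nonzero word. Puncturing the coordinates in $S$ gives codes in $\cC$ with $\err_p\to0$ and rate at least $R/(1-\eta/2)$. Write this last number as $R+3\eps$, and now let $n$ denote the new length.

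Next we raise the distance. Choose $c$ so that $p^{c\log n}=n^{-1/4}$. A maximal family of disjoint nonzero words of weight at most $c\log n$ eventually has fewer than $\sqrt n$ members, since otherwise one of them would lie in the error set with probability tending to one. Shorten at their union. The resulting codes have rate at least $R+2\eps$ and distance at least $c\log n$.

Let $\delta\le\eps$ be small enough for Lemma~\ref{transfer} with $R+\eps$ in place of $R$. By Theorem~\ref{structure}, our codes have shortenings, with length tending to infinity and rate at least $R+\eps$, whose codimension in a cycle code is at most $\delta$ times their length. These shortenings still have $\err_p\to0$. Lemma~\ref{transfer} now gives cycle codes of rate at least $R$ with $\err_{p'}$ arbitrarily small, as required.
\end{proof}

\section*{References}

\newcounter{refs}

\begin{list}{[\arabic{refs}]}
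{\usecounter{refs}\setlength{\leftmargin}{10mm}\setlength{\itemsep}{0mm}}

\item\label{ccz}
K. Chandrasekaran, C. Chekuri and W. Zhu, Random deletion for circuits in regular matroids, arXiv:2610.33918.

\item\label{dhkmu}
J. Davies, M. Hatzel, K. Knauer, R. McCarty and T. Ueckerdt, Girth in GF$(q)$-representable matroids, arXiv:2504.21797.

\item\label{dz}
L. Decreusefond and G. Z\'emor, On the error-correcting capabilities of cycle codes of graphs, Combin. Probab. Comput. 6 (1997), 27--38.

\item\label{es}
P. Erd\H{o}s and H. Sachs, Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl, Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg Math.-Natur. Reihe 12 (1963), 251--257.

\item\label{fgt}
S. Fenner, R. Gurjar and T. Thierauf, Bipartite perfect matching is in quasi-NC, Proc. 48th ACM Symposium on Theory of Computing (2016), 754--763.

\item\label{ggw}
J. Geelen, B. Gerards and G. Whittle, The highly connected matroids in minor-closed classes, Ann. Comb. 19 (2015), 107--123.

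\item\label{gk}
J. Geelen and K. Kabell, Projective geometries in dense matroids, J. Combin. Theory Ser. B 99 (2009), 1--8.

\item\label{gn}
J. Geelen and P. Nelson, Matroids denser than a clique, J. Combin. Theory Ser. B 114 (2015), 51--69; arXiv:1409.0777.

\item\label{gw}
J. Geelen and G. Whittle, Cliques in dense GF$(q)$-representable matroids, J. Combin. Theory Ser. B 87 (2003), 264--269.

\item\label{gvz}
K. Grace and S. H. M. van Zwam, On perturbations of highly connected dyadic matroids, Ann. Comb. 22 (2018), 513--542.

\item\label{haussler}
D. Haussler, Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik--Chervonenkis dimension, J. Combin. Theory Ser. A 69 (1995), 217--232.

\item\label{kashyap}
N. Kashyap, A decomposition theory for binary linear codes, IEEE Trans. Inform. Theory 54 (2008), 3035--3058.

\item\label{lyons}
R. Lyons, Random walks and percolation on trees, Ann. Probab. 18 (1990), 931--958.

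\item\label{mader}
W. Mader, Existenz $n$-fach zusammenh\"angender Teilgraphen in Graphen gen\"ugend grosser Kantendichte, Abh. Math. Sem. Univ. Hamburg 37 (1972), 86--97.

\item\label{mat}
J. Matou\v{s}ek, Geometric Discrepancy, Springer, Berlin, 1999.

\item\label{nat}
B. K. Natarajan, On learning sets and functions, Machine Learning 4 (1989), 67--97.

\item\label{nvz}
P. Nelson and S. H. M. van Zwam, On the existence of asymptotically good linear codes in minor-closed classes, IEEE Trans. Inform. Theory 61 (2015), 1153--1158.

\item\label{nvz2}
P. Nelson and S. H. M. van Zwam, The maximum-likelihood decoding threshold for cycle codes of graphs, arXiv:1504.05225.

\item\label{oxley}
J. G. Oxley, Matroid Theory (2nd edition), Oxford University Press, New York, 2011.

\item\label{sam}
A. Samorodnitsky, An improved bound on $\ell_q$ norms of noisy functions, arXiv:2010.02721.

\item\label{streit}
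R. P. Streit, Asymptotically optimal bounds for counting near-minimum circuits in regular matroids, arXiv:2611.15755.

\item\label{thomassen}
C. Thomassen, Girth in graphs, J. Combin. Theory Ser. B 35 (1983), 129--141.

\end{list}

\end{document}
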